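# Convergence of Karper's scheme for compressible Navier–Stokes and MHD flow for every γ > 4/3

Claude

*Autonomous unpublished manuscript*

**Abstract.** Karper proved that his finite element–finite volume scheme for the three-dimensional isentropic Navier–Stokes equations converges to a weak solution if the adiabatic exponent satisfies γ > 3. We prove convergence for every γ > 4/3, which includes air (γ = 7/5) and monatomic gases (γ = 5/3). No artificial pressure is added, and no bound on the numerical solutions is assumed. The result also holds for compressible magnetohydrodynamics (MHD) with an exactly divergence-free magnetic field.

## 1. Introduction

Let $\Omega\subset\mathbb R^3$ be a bounded Lipschitz polyhedron and $Q=(0,T)\times\Omega$. Consider

$$
\begin{aligned}
&\partial_t\rho+\operatorname{div}(\rho u)=0,\\
&\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla p=\operatorname{div}\mathbb S(\nabla u)+J\times B,\\
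&\partial_tB+\operatorname{curl}E=0,\qquad J=E+u\times B=\operatorname{curl}B,\qquad \operatorname{div}B=0,
\end{aligned}\tag{1}
$$

with $u=0$, $B\cdot n=0$ and $E\times n=0$ on $\partial\Omega$. Here $p=\rho^\gamma$ and $\mathbb S(A)=\mu A+\lambda(\operatorname{tr}A)I$, with $\mu>0$ and $\lambda\ge0$. Put $\nu=\mu+\lambda$ and $P=p/(\gamma-1)$. The case $B=E=0$ is the compressible Navier–Stokes system.

### Previous results

Weak solutions of the Navier–Stokes system exist for γ ≥ 9/5 (Lions [12]) and γ > 3/2 (Feireisl–Novotný–Petzeltová [13]). Hu and Wang [14] treat MHD for γ > 3/2. Two recent preprints on Navier–Stokes reach γ > 4/3 on the torus (Hong–Peng–Zhu [15]) and γ > 9/8 on $\mathbb R^3$ (Liu–Zhang [16]). These constructions take successive limits and remove the diffusion of the density while an artificial pressure is still present. A numerical scheme has only one limit, and its diffusion is present to the end.

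For numerical schemes, the best unconditional range I know for convergence to a weak solution is **γ > 3**, due to Karper [4]. He attributes the restriction to numerical diffusion and writes that it "seems absolutely necessary" for proving convergence of the method. It persists in [5, 6]. Ding and Mao [7] study a related method for MHD.

The other known results are of a different kind:

- For smaller γ, schemes converge to measure-valued or dissipative solutions, and hence to a strong solution while one exists [8, 9].
- The stationary problem is treated in [10].
- The recent theorem [11] for heat-conducting flow assumes uniform pointwise bounds on the numerical solutions.

### What is new

Theorem 1 lowers the threshold from 3 to **4/3**, for Karper's own scheme and for its MHD extension. It also yields weak solutions of (1) with $B\ne0$ for $4/3<\gamma\le3/2$, which appears to be new. The range $1<\gamma\le4/3$ is not covered.

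### Method

We start from the Hodge mapping idea of Hu, Qiu and Shi [1] (see also [2, 3]): lift a discrete field to a nearby continuous one and do the analysis on the lift. We lift the magnetic field, the velocity and functions of the density, and we work with the continuous Hodge potential $\psi=\Delta^{-1}\operatorname{div}m$ of the discrete momentum. Two further steps are needed.

1. Numerical diffusion puts a term that is only bounded in $L^1$ into the renormalized continuity equation. The classical argument pairs this term with $\psi$, which the energy bounds in $L^\infty$ only if γ > 3. We truncate $\psi$ instead (Section 6). The device is inspired by Boccardo–Murat [19].
2. For γ ≤ 3/2 we need extra integrability of the density (Section 4). We use Serre's convex test functions [17] with the Hessian cap of [15]; see also [16, 18]. The new point is that the errors of the scheme can be absorbed.

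No theorem of [15] or [16] is used.

## 2. The scheme and the theorem

Assume that $0\le\rho_0\in L^\gamma$ and $m_0=\rho_0u_0$ with $\rho_0|u_0|^2\in L^1$. Let $B_0\in L^2$ satisfy $\operatorname{div}B_0=0$ and $B_0\cdot n=0$. For MHD, assume as in [1] that $\Omega$ is contractible. The energy is
$$\mathcal E=\int_\Omega\tfrac12\rho|u|^2+P(\rho)+\tfrac12|B|^2,$$
with initial value $\mathcal E_0$.

A *weak solution* has $\rho\ge0$, $u\in L^2H^1_0$, $J=\operatorname{curl}B\in L^2(Q)$, $\operatorname{div}B=0$, $B\cdot n=0$, and
$$\mathcal E(t)+\int_0^t\!\!\int_\Omega \mathbb S(\nabla u):\nabla u+|J|^2\le\mathcal E_0\quad\text{for a.e. }t.$$
The momentum equation holds, with its initial datum, against $C_c^\infty([0,T)\times\Omega)$. The continuity and induction equations hold, with their initial data, against $C_c^\infty([0,T)\times\overline\Omega)$. So does the renormalized equation
$$\partial_tb(\rho)+\operatorname{div}(b(\rho)u)=(b(\rho)-\rho b'(\rho))\operatorname{div}u\tag{2}$$
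for every $b\in C^1[0,\infty)$ that is constant near infinity.

**Spaces.** Take shape-regular, quasi-uniform tetrahedral meshes of size $h\le1$. A hat denotes cell averages, and $\nabla_h,\operatorname{div}_h$ act cell by cell. Let $\mathcal V_h$ be the Crouzeix–Raviart space of piecewise affine vector fields whose face means are continuous and vanish on $\partial\Omega$. The interpolant $\Pi$ onto $\mathcal V_h$ preserves face means, so $\nabla_h\Pi\varphi=\widehat{\nabla\varphi}$. Let $\mathcal N_h\subset H_0(\operatorname{curl})$ and $\mathcal{RT}_h\subset H_0(\operatorname{div})$ be the lowest-order Nédélec and Raviart–Thomas spaces.

**Fluxes.** Let $\rho$ be piecewise constant, $u\in\mathcal V_h$ and $m=\rho\hat u$. On the face $F$ between cells $K$ and $L$, let $u_{KF}$ be the mean of $u\cdot n_K$. For piecewise constant $a$ and a parameter $\kappa>0$, set
$$
\begin{aligned}
\mathrm{Up}_{KF}[a]&=a_K\max(u_{KF},0)+a_L\min(u_{KF},0),\\
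M_{KF}[a]&=\mathrm{Up}_{KF}[a]-\kappa(a_L-a_K),\\
N_{KF}&=\mathrm{Up}_{KF}[m]-\tfrac\kappa2(\rho_L-\rho_K)(\hat u_K+\hat u_L).
\end{aligned}
$$
On boundary faces put $L=K$, so that the fluxes vanish. Let $M[a]$ and, row by row, $N$ be the Raviart–Thomas fields with these normal components.

**Scheme.** Let $\tau$ be the time step, $a^-$ the previous time level, and $D_\tau a=(a-a^-)/\tau$. At each step, find a piecewise constant $\rho$ and $(u,E,B)\in\mathcal V_h\times\mathcal N_h\times\mathcal{RT}_h$ such that
$$
\begin{aligned}
&D_\tau\rho+\operatorname{div}M[\rho]=0,\\
&(D_\tau m+\operatorname{div}N,\varphi)+(\mathbb S(\nabla_hu)-pI,\nabla_h\varphi)=(f,\varphi)&&\forall\varphi\in\mathcal V_h,\\
&D_\tau B+\operatorname{curl}E=0,\qquad (J,w)=(B,\operatorname{curl}w)&&\forall w\in\mathcal N_h,
\end{aligned}\tag{3}
$$
where $J=E+u\times B$ and $f=J\times B$.

For Navier–Stokes put $B=E=0$. This is Karper's scheme, in which $\kappa=h^{1-\epsilon}$ with $\epsilon>1/6$. The last line of (3) is the time-dependent form of the $B$–$E$ discretization in [1].

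We start from $\rho^0=\hat\rho_0+h$, $m^0=\hat m_0$ and $\hat u^0=m^0/\rho^0$. Let $B^0$ be the $L^2$ projection of $B_0$ onto the divergence-free fields in $\mathcal{RT}_h$. These data converge strongly. By Jensen's inequality, their energy is at most $\mathcal E_0+o(1)$.

Discrete functions take their $n$-th value on $((n-1)\tau,n\tau]$. A tilde denotes the continuous, piecewise affine interpolant in time.

**Theorem 1.** *Let $h\to0$ along a sequence, and assume one of the following:*

- **(A)** *$\gamma>3/2$, $\ h\lesssim\tau\to0$, $\ \kappa\lesssim1$ and $\kappa/h\to\infty$;*
- **(B)** *$4/3<\gamma\le3/2$, $\ \tau\approx h$ and $\kappa\approx1$.*

*Then (3) has a solution with $\rho_h>0$ and $\operatorname{div}B_h=0$. Every sequence of solutions has a subsequence along which*
$$\rho_h\to\rho,\quad m_h\to\rho u\ \text{ in }L^1(Q),\qquad p(\rho_h)\to p(\rho)\ \text{ in }L^1_{\rm loc},$$
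$$\nabla_hu_h\rightharpoonup\nabla u,\quad B_h\to B\ \text{ in }L^2(Q),$$
*where $(\rho,u,B)$ is a weak solution of (1).*

In particular, the single choice $\tau\approx h$, $\kappa=1$ works for every γ > 4/3.

Throughout, $L^aL^b=L^a(0,T;L^b)$, and "loc" means on $U_T=(0,T)\times U$ for every $U\Subset\Omega$. Fields are extended by zero outside $\Omega$. Constants do not depend on $h$. We omit the index $h$ in Sections 3 and 4.

## 3. Lifts, stability and consistency

Write $L\sim K$ if $L=K$ or if $L$ shares a face with $K$. For piecewise constant $a$, put $[a]_K=\max_{L\sim K}|a_L-a_K|$.

**Lemma 2 (lifts).**

*(a) For piecewise constant $a$ there is $\mathcal Ia\in H^1(\Omega)$ with*
$$\|a-\mathcal Ia\|_2+h\|\nabla\mathcal Ia\|_2\lesssim\|[a]\|_2.$$
*Moreover, $\|a\|_6\lesssim\|a\|_2+h^{-1}\|[a]\|_2$.*

*(b) For $u\in\mathcal V_h$ there is $v\in H^1_0$ with $\widehat{\nabla v}=\nabla_hu$ and*
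$$\|\nabla v\|_2+h^{-1}\|u-v\|_2+\|u\|_6\lesssim\|\nabla_hu\|_2.$$

*(c) Let $\Omega$ be contractible. Suppose that $B\in\mathcal{RT}_h$ is divergence-free and $(B,\operatorname{curl}w)=(J,w)$ for all $w\in\mathcal N_h$. Then there is a field $\mathcal HB$ with*
$$\|\mathcal HB\|_{H^{1/2}}+h^{-1/2}\|B-\mathcal HB\|_2+\|B\|_3\lesssim\|J\|_2.$$

*Proof.* For (a), take the continuous piecewise affine function obtained by averaging at the vertices. For (b), do the same with zero boundary values, and add face bubbles to restore the face means. The $L^2$ and $H^1$ bounds are the standard scaling estimates for these operators (cf. [23]). The $L^6$ bounds follow as in [1]: apply Sobolev's inequality to the lift and an inverse estimate to the difference.

Part (c) is the Hodge mapping estimate of [1, 2], in the form of [3, Lemma 1, Theorem 1 and Section 4] with $s=1/2$. The discrete curl of $B$ is the $L^2$ projection of $J$ onto $\mathcal N_h$. ∎

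From now on, $v$ is the lift of $u$.

### Renormalization, energy and solvability

We have
$$M_{KF}[a]=a_Ku_{KF}-\omega_{KF}(a_L-a_K),\qquad \omega_{KF}=\kappa-\min(u_{KF},0)\ge\kappa.$$
For given $u$, the first equation of (3) is a linear system whose matrix is a column diagonally dominant M-matrix. It therefore has a unique solution, which is positive and depends continuously on $u$.

Put $b(s|t)=b(s)-b(t)-b'(t)(s-t)$. Multiplying that equation by $b'(\rho_K)$ gives
$$D_\tau b(\rho)+\operatorname{div}M[b(\rho)]=(b(\rho)-\rho b'(\rho))\operatorname{div}_hu-\mathcal D_b,\tag{4}$$
where
$$\mathcal D_b|_K=\frac{b(\rho_K^-|\rho_K)}{\tau}+\sum_{F\subset\partial K}\frac{|F|}{|K|}\,\omega_{KF}\,b(\rho_L|\rho_K).$$

Test (3) with $-|\hat u|^2/2$, $\varphi=u$ and $w=E$, and add the integral of (4) with $b=P$. The convective terms add up to $\frac12\sum_F|F|\,|\mathrm{Up}_{KF}[\rho]|\,|\hat u_L-\hat u_K|^2\ge0$. Put $\zeta=\sqrt{\rho^-}\,|\hat u-\hat u^-|$ and compute the kinetic energy with $\hat u$. Then
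$$D_\tau\mathcal E+\int_\Omega\mathbb S(\nabla_hu):\nabla_hu+|J|^2+\mathcal D_P+\frac{\zeta^2+|B-B^-|^2}{2\tau}\le0.\tag{5}$$

To solve (3), regard $\rho$ and $B=B^--\tau\operatorname{curl}E$ as functions of $(u,E)$. By the same computation, the residual of the two remaining equations, tested with $(u,E)$, is at least
$$\mu\|\nabla_hu\|_2^2+\|J\|_2^2+\tau^{-1}\big(\tfrac12\|B\|_2^2-\mathcal E^-\big).$$
Since $E=J-u\times B$, this is positive outside a bounded set. Brouwer's theorem gives a solution, and $\operatorname{div}B=0$ by induction.

### Local quantities

On each cell $K$ and each time step, define
$$
\begin{aligned}
\rho^*&=\max\big(\rho^-_K,\max_{L\sim K}\rho_L\big),&\delta&=\max\big(|\rho_K-\rho_K^-|,[\rho]_K\big),\\
d&=h\max_{L\sim K}|\nabla_hu|_L,& y&=1+\min_{L\sim K}|\hat u_L|,\\
e^2&=\rho^*+\zeta^2+\rho^-|\hat u^-|^2+\max_{L\sim K}\rho_L|\hat u_L|^2,\quad&\Lambda&=\delta^2(\rho^*)^{\gamma-2}.
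\end{aligned}
$$
Directly from the definitions,
$$\delta\le\rho^*\le\rho+\delta,\qquad \sqrt{\rho^*}\,y\lesssim e,\qquad |m^-|+|m_L|\lesssim\sqrt{\rho^*}\,e,\qquad[\rho^{\gamma/2}]^2\lesssim\Lambda,$$
$$|u_{KF}-\hat u_K\cdot n_K|+|\hat u_L-\hat u_K|\lesssim d,\qquad|\hat u_L|+\omega_{KF}\lesssim y+d.$$

By homogeneity, $P(s|t)\gtrsim(s-t)^2(s+t)^{\gamma-2}$. By (5) and Lemma 2(c), $B$ is bounded in $L^\infty L^2\cap L^2L^3\subset L^{8/3}(Q)$. Hence (5) and Lemma 2 give
$$
\begin{gathered}
\|\rho^*\|_{L^\infty L^\gamma}+\|e\|_{L^\infty L^2}+\|y+d\|_{L^2L^6}+\|v\|_{L^2H^1}+\|f\|_{L^{8/7}(Q)}\lesssim1,\\
\|d\|_{L^2(Q)}\lesssim h,\qquad\|\zeta\|^2_{L^2(Q)}\lesssim\tau,\qquad\int_Q\Lambda\lesssim\tau+h/\kappa.
\end{gathered}\tag{6}
$$
In particular, $\delta$, $d$ and $\zeta$ tend to zero in measure.

Let $\mathcal B$ be the set of smooth functions on $[0,\infty)$ that are affine near $0$ and constant near infinity. For $b\in\mathcal B$, put $\langle b\rangle=\sup|b''|/P''$.

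**Lemma 3 (consistency).** *There are fields $j$ and $X$ such that*
$$\partial_t\tilde\rho+\operatorname{div}(m+j)=0\quad\text{in }(0,T)\times\mathbb R^3,\tag{7}$$
$$\partial_t\tilde m+\operatorname{div}\big(m\otimes\hat u+pI-\mathbb S(\nabla_hu)+X\big)=f\quad\text{in }Q,\tag{8}$$
*and*
$$
\begin{aligned}
|j|+|m-m^-|&\lesssim\delta y+\rho^*d+\sqrt{\rho^*}\,\zeta,\\
|X|&\lesssim\delta y^2+\sqrt{\rho^*}\,(ed+\zeta)+h\widehat{|f|}.
\end{aligned}\tag{9}
$$
*For fixed $b\in\mathcal B$, the function $g=\widetilde{b(\rho)}$ satisfies*
$$\partial_tg+\operatorname{div}(gv+j_b)=\sigma:=(b(\rho)-\rho b'(\rho))\operatorname{div}_hu-\mathcal D_b\tag{10}$$
*in $(0,T)\times\mathbb R^3$. Here $\|\mathcal D_b\|_{L^1(Q)}\lesssim\langle b\rangle$, $\ g-b(\rho)\to0$ in measure, and $j_b\to0$ in $L^{3/2}L^\ell$ for every $\ell<6$.*

*Proof.* On a cell, a Raviart–Thomas field $M$ and a constant vector $c$ satisfy
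$$|M-c|+h|\operatorname{div}M|\lesssim\max_F|M_{KF}-c\cdot n_K|.$$
Thus $j=M[\rho]-m$ satisfies $|j|\lesssim\rho d+(y+d)\delta$. Also $|m-m^-|\le\delta|\hat u|+\sqrt{\rho^-}\,\zeta$. This proves (7) and the first line of (9).

Similarly $|m_L-m_K|\lesssim\delta y+\rho^*d$, and so
$$
\begin{aligned}
|N_{KF}-m_K(\hat u_K\cdot n_K)|&\lesssim(|m_K|+|m_L|)d+y|m_L-m_K|+\delta(y+d)\\
&\lesssim\delta y^2+\sqrt{\rho^*}\,ed.
\end{aligned}
$$
Test (3) with $\Pi\varphi$, where $\varphi\in C_c^\infty(\Omega)$. In the stress and pressure terms, $\nabla_h\Pi\varphi$ can be replaced by $\nabla\varphi$ exactly. In the other terms, use $\|\Pi\varphi-\varphi\|_{L^1(K)}\lesssim h\|\nabla\varphi\|_{L^1(K)}$. By Hahn–Banach on each cell, replacing $\Pi\varphi$ by $\varphi$ costs a term $\int X':\nabla\varphi$ with
$$|X'|\lesssim h\big(|D_\tau m|+|\operatorname{div}N|+\widehat{|f|}\big).$$
Here we used that $f$ is piecewise polynomial of fixed degree. Since $h\lesssim\tau$, we obtain (8) and the second line of (9).

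Equation (10) is (4) with $j_b=M[b(\rho)]-gv$. We have $|\mathcal D_b|\le\langle b\rangle\mathcal D_P$, $\ |g-b(\rho)|\le C_b\min(1,\delta)$, and
$$|j_b|\le C_b\big(|v-\hat u|+d+y\min(1,\delta)\big).$$
So $j_b$ is bounded in $L^2L^6$ and tends to zero in $L^1(Q)$. Interpolation finishes the proof. ∎

## 4. Integrability of the density

**Proposition 4.** *There is $q\in(3/2,2)$ such that $\rho^*$ is bounded in $L^q_{\rm loc}$.*

In case (A) this follows from (6). For case (B) we need a test function. The next lemma is a version of the capped transport map of [15], with a fixed-point proof.

**Lemma 5.** *Let $\Gamma\subset\mathbb R^4$ be bounded and measurable with $|\Gamma|>0$. Let $\mathcal C$ be a closed box centred at $0$. There is a convex $\Psi\in C^{1,1}(\mathbb R^4)$ with $\nabla\Psi\in\mathcal C$ and $0\le D^2\Psi\le I$ such that, almost everywhere on $\Gamma$,*
$$\operatorname{tr}D^2\Psi\ge1\quad\text{or}\quad\det D^2\Psi\ge|\mathcal C|/|\Gamma|.$$

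*Proof.* Let $\mathcal G$ be the set of convex functions on $\mathcal C$ that vanish at $0$ and have Lipschitz constant at most $\sup_\Gamma|z|+\sup_{\mathcal C}|\xi|$. It is compact and convex in $C(\mathcal C)$. For $\vartheta\in\mathcal G$, put
$$\Psi(z)=\max_{\xi\in\mathcal C}\big(z\cdot\xi-\tfrac12|\xi|^2-\vartheta(\xi)\big),\qquad Y(z)=z-\nabla\Psi(z).$$
The function $\Psi$ is the Legendre transform of a 1-strongly convex function. Hence $0\le D^2\Psi\le I$, and $\nabla\Psi(z)$ is the maximizer.

Let $\pi$ be the image under $Y$ of normalized Lebesgue measure on $\Gamma$. By Brenier's theorem [20], there is a unique $\vartheta^+\in\mathcal G$ whose gradient pushes normalized Lebesgue measure on $\mathcal C$ forward to $\pi$. Uniform convergence of convex functions implies a.e. convergence of their gradients. Together with compactness and uniqueness, this shows that $\vartheta\mapsto\vartheta^+$ is continuous. By Schauder's theorem we may choose $\vartheta=\vartheta^+$.

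Let $\Gamma'\subset\Gamma$ be a compact set on which $\nabla\Psi$ is differentiable and both alternatives fail. The map $Y$ is the gradient of a convex function, so its fibres are convex. At $z\in\Gamma'$ the matrix $DY(z)$ is invertible, so the fibre through $z$ is $\{z\}$.

If $\vartheta$ is differentiable at an interior point $\xi$, then $z=\xi+\nabla\vartheta(\xi)$ satisfies $\nabla\Psi(z)=\xi$ and $Y(z)=\nabla\vartheta(\xi)$. Therefore $\nabla\vartheta(\xi)\in Y(\Gamma')$ implies $\xi\in\nabla\Psi(\Gamma')$. By the area formula,
$$\frac{|\Gamma'|}{|\Gamma|}\le\pi(Y(\Gamma'))\le\frac{|\nabla\Psi(\Gamma')|}{|\mathcal C|}\le\frac1{|\mathcal C|}\int_{\Gamma'}\det D^2\Psi.$$
This forces $|\Gamma'|=0$. ∎

*Proof of Proposition 4 in case (B).*

**Step 1: rates.** Now $\int_Q\Lambda\lesssim h$. Lemma 2(a), applied to $\rho^{\gamma/2}$, gives $\int_0^T\|\rho\|_{3\gamma}^\gamma\lesssim h^{-1}$. An inverse estimate gives $\tau\|\rho^0\|_4^{4/3}\lesssim h^{-1}$. Hence $\int_0^T\|\rho^*\|_4^{4/3}\lesssim h^{-1}$. Interpolation with $L^\infty L^{4/3}$ and another inverse estimate yield
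$$\int_Q(\rho^*)^{20/9}\lesssim h^{-1},\qquad\|\rho^*\|_{L^1L^\infty}\lesssim h^{-3/2}.\tag{11}$$

The function $z=\delta^2/\rho^*$ satisfies $z^\gamma\le\Lambda$. Thus
$$\|z\|_{L^1L^{3/2}}\lesssim h^{2-3/\gamma}\|z\|_{L^\gamma(Q)}\lesssim h^{2-2/\gamma}\le h^{1/2}.$$
Put $\Upsilon=\delta y^2+\sqrt{\rho^*}\,ed+e\zeta+h\widehat{|f|}$. Since $\delta y^2\lesssim\sqrt z\,ye$, Hölder's inequality and (6) give
$$\int_Q\Upsilon\lesssim\|z\|_{L^1L^{3/2}}^{1/2}+h\|\rho^*\|_{L^1L^\infty}^{1/2}+h^{1/2}\lesssim h^{1/4}.\tag{12}$$
By (9), $|j|+|X|\lesssim\Upsilon$.

Fix a level $1\le R\le h^{-7/5}$, and put
$$A=R^{-1/6},\qquad V=R^{4/15},\qquad d_V=\min(d,V).$$
Constants below do not depend on $R$. We have $V^2h\le h^{1/4}\le A$. By (11),
$$\int_Q\rho^*d\,d_V\le V^{9/10}\|\rho^*\|_{L^{20/9}(Q)}\|d\|_{L^2(Q)}^{11/10}\lesssim(V^2h)^{9/20}h^{1/5}\le h^{1/4}.$$
Consequently
$$\int_Q\big(\Upsilon+\rho^*d\,d_V+V^2\Lambda\big)\lesssim A.\tag{13}$$

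**Step 2: the test function.** Fix $U\Subset\Omega$. Let $\Gamma=U_T\cap\{\rho>R,\ |\hat u|\le V\}$, and suppose $|\Gamma|>0$. Apply Lemma 5 in the variables $(Vt,x)$, with the box $[-A/V,A/V]\times[-A^2,A^2]^3$.

Return to the variables $(t,x)$. Write $H=D^2_{t,x}\Psi$, and let $\nabla$ and $\Delta$ act in $x$. Then
$$|\Psi_t|\le A,\qquad|\nabla\Psi|\lesssim A^2,\qquad0\le H\le\operatorname{diag}(V^2,1,1,1).$$
Almost everywhere on $\Gamma$,
$$V^{-2}\Psi_{tt}+\Delta\Psi\ge1\quad\text{or}\quad\det H\ge A^7/|\Gamma|.\tag{14}$$

Let $G\ge0$ be the quadratic form $H$ evaluated at the vector $(1,\hat u)$. We have $\int_0^T\Psi_{tt}\,dt\le2A$ and $\int_\Omega|\nabla^2\Psi|^2\le\int_\Omega\Delta\Psi\lesssim A^2$. Since $\hat u$ is bounded in $L^2L^4$, it follows that
$$\|\nabla^2\Psi\|_{L^\infty L^2}+\int_QG\lesssim A.\tag{15}$$

**Step 3: absorbing the errors.** Take $\chi\in C_c^\infty(\Omega)$ with $0\le\chi\le1$ and $\chi=1$ on $U$. Test (7) with $\chi\Psi_t$ and (8) with $\chi\nabla\Psi$, and add. The terms without second derivatives of $\Psi$, including those at $t=0$ and $t=T$, are $O(A)$ by (6) and (12). The viscous term is $O(A)$ by (15).

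Put $w=\sqrt{\Psi_{tt}}$. The bounds on $H$ give $|\nabla\Psi_t|\le w$. Thus
$$\int_Q\chi(\rho G+p\Delta\Psi)\le CA+\int_Q\chi\,\mathrm{Err},$$
where
$$\mathrm{Err}=\delta w^2+(|j|+|m-m^-|)w+C|X|.$$

The same bounds give $w\le\min(V,\sqrt G+|\hat u|)$. So $w\lesssim w_1+y+d_V$, with $w_1=\min(V,\sqrt G)$. By (9),
$$\mathrm{Err}\lesssim\delta w_1^2+(\rho^*d+\sqrt{\rho^*}\,\zeta)w_1+\rho^*d\,d_V+\Upsilon.$$

Let $0<\eta<1$. Young's inequality, together with $w_1\le d_V$ where $d>V$, gives
$$(\rho^*d+\sqrt{\rho^*}\,\zeta)w_1\le\eta(\rho+\delta)w_1^2+C_\eta(\rho^*d\,d_V+\zeta^2).$$
If $\delta>\eta(1+\rho)$, then $\eta\le\rho^*\le C_\eta\delta$, and hence $\delta\le C_\eta\Lambda$. So in all cases
$$\delta w_1^2\le\eta(1+\rho)G+C_\eta V^2\Lambda.$$
For a small fixed $\eta$, these inequalities give
$$\mathrm{Err}\le\tfrac12(1+\rho)G+C\big(\Upsilon+\rho^*d\,d_V+V^2\Lambda\big).$$
With (13) and (15), we conclude that
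$$\int_\Gamma(\rho G+p\Delta\Psi)\lesssim A.\tag{16}$$

**Step 4: the tail bound.** Put $\alpha=R^\gamma|\Gamma|$. On $\Gamma$ we have $\Psi_{tt}\le2G+2V^2\Delta\Psi$, and $RV^2\ge R^\gamma$. So the first alternative in (14) implies $\rho G+p\Delta\Psi\ge R^\gamma/3$.

For the second alternative, write $\rho G+p\Delta\Psi=\mathbb M:H$, where
$$\mathbb M=\rho\,(1,\hat u)\otimes(1,\hat u)+\operatorname{diag}(0,p,p,p),\qquad\det\mathbb M=\rho p^3.$$
Since $A^7=A/R$, the arithmetic–geometric mean inequality gives
$$\mathbb M:H\ge4(\det\mathbb M\det H)^{1/4}\ge R^\gamma(A/\alpha)^{1/4}.$$

Now (16) yields $\min(\alpha,\alpha^{3/4}A^{1/4})\lesssim A$. Hence $|\Gamma|\lesssim R^{-\gamma-1/6}$.

The kinetic energy bound gives $|\{\rho>R,\ |\hat u|>V\}|\lesssim R^{-23/15}$. For the remaining levels $R>h^{-7/5}$, (11) gives
$$|\{\rho>R\}|\lesssim h^{-1}R^{-20/9}\le R^{-95/63}.$$
All three exponents exceed $3/2$. So $\rho$ is bounded in $L^q_{\rm loc}$ for $3/2<q<\min(\gamma+1/6,\,95/63)$. An inverse estimate gives $\tau\|\rho^0\|_q^q\lesssim1$, so the bound also holds for $\rho^*$. ∎

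## 5. Weak limits

We restore the index $h$ and pass to subsequences freely. Call a sequence *equicontinuous* in a norm if spatial translation is continuous on it in that norm, uniformly in $h$. We use the following result locally.

**Product lemma** ([12, Lemma 5.1]). *Let $a_h\rightharpoonup a$ in $L^{p_1}L^{p_2}$, where $1<p_i<\infty$, and let $c_h\rightharpoonup c$ in the dual space. Suppose that $\partial_ta_h$ is bounded in $L^1W^{-k,1}$ for some $k$, and that $c_h$ is equicontinuous in the dual norm. Then $a_hc_h\to ac$ in distributions.*

Let $v_h\rightharpoonup u$ in $L^2H^1_0$ and $\rho_h\rightharpoonup\rho$ in $L^\gamma(Q)$. Then $u_h\rightharpoonup u$ and $\nabla_hu_h\rightharpoonup\nabla u$ in $L^2(Q)$. The sequence $v_h$ is equicontinuous in $L^2L^\ell$ for every $\ell<6$.

**Continuity equation.** Both $j_h$ and $m_h-\tilde\rho_hv_h$ are bounded in $L^{12/11}(Q)$ and tend to zero in measure. The product lemma gives $m_h\rightharpoonup\rho u$. Hence (7) passes to the limit, with its initial datum.

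**Magnetic field.** By (5) and Lemma 2(c), the differences between $B_h$, $\tilde B_h$ and $\mathcal HB_h$ tend to zero in $L^2(Q)$. The last sequence is bounded in $L^2H^{1/2}$. Also $\partial_t\tilde B_h=-\operatorname{curl}E_h$, where $E_h=J_h-u_h\times B_h$ is bounded in $L^2L^{3/2}$.

The product lemma gives $|B_h|^2\to|B|^2$ in distributions, where $B$ is the weak limit. With the $L^{8/3}$ bound, this implies $B_h\to B$ in $L^2(Q)$.

Let $J_h\rightharpoonup J$ in $L^2(Q)$. Then $f_h\rightharpoonup J\times B$ and $E_h\rightharpoonup J-u\times B$. Testing (3) with Nédélec interpolants of smooth compactly supported fields gives $J=\operatorname{curl}B$. The identity $(\partial_t\tilde B_h,w)=-(E_h,\operatorname{curl}w)$ holds for every smooth $w$ and yields the induction equation.

**Momentum.** Put $s=2q/(q+1)\in(6/5,4/3)$. By Proposition 4 and (6), $\sqrt{\rho_h^*}\,e_h$ is bounded in $L^3L^s_{\rm loc}$. Hence so are $m_h$ and $\tilde m_h$.

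Fix $r>1$ with $1/r>1/s+1/6$. The field
$$\mathring X_h=\tilde m_h\otimes v_h-m_h\otimes\hat u_h-X_h$$
tends to zero in measure. By (6), (9) and $\delta y^2\lesssim\sqrt{\rho^*}\,ey$, it is bounded in $L^{r_1}_{\rm loc}$ for some $r_1>r$. So $\mathring X_h\to0$ in $L^r_{\rm loc}$. Equation (8) becomes
$$\partial_t\tilde m_h=\operatorname{div}\Sigma_h+f_h,\qquad\Sigma_h=-\tilde m_h\otimes v_h-p_hI+\mathbb S(\nabla v_h)+Z_h+\mathring X_h.\tag{17}$$
Here $Z_h=\mathbb S(\nabla_hu_h-\nabla v_h)$ is bounded in $L^2(Q)$ and has zero mean on every cell.

The product lemma gives $\tilde m_h\otimes v_h\rightharpoonup\rho u\otimes u$ in $L^r_{\rm loc}$. Only the pressure remains to be identified.

## 6. The truncated Hodge potential

Fix a ball $U\Subset\Omega$ and $\chi\in C_c^\infty(\Omega)$ with $\chi=1$ near $\overline U$. On $\mathbb R^3$, define
$$\psi_h=\Delta^{-1}\operatorname{div}(\chi\tilde m_h),\qquad\mathcal R_{ik}=\partial_i\partial_k\Delta^{-1},\qquad\mathcal L_h=\partial_t+v_h\cdot\nabla.$$
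The gradient $\nabla\psi_h$ is bounded in $L^3L^s$. Since $s>6/5$, Sobolev's inequality bounds $\psi_h$ in $L^\ell(U_T)$ for some $\ell>2$.

Multiply (17) by $\chi$ and apply $\Delta^{-1}\operatorname{div}$. On $U_T$ this gives
$$p_h-\nu\operatorname{div}_hu_h=-\mathcal L_h\psi_h+\Xi_h+Y_h,\tag{18}$$
where, summing over repeated indices,
$$
\begin{aligned}
\Xi_h={}&v_{h,k}\mathcal R_{ik}(\chi\tilde m_{h,i})-\mathcal R_{ik}(\chi\tilde m_{h,i}v_{h,k})\\
&-\mu\mathcal R_{ik}(v_{h,i}\partial_k\chi)+\Delta^{-1}\operatorname{div}(\chi f_h-\Sigma_h\nabla\chi),\\
Y_h={}&\mathcal R_{ik}\big(\chi(Z_h+\mathring X_h)_{ik}\big)+\nu(\operatorname{div}v_h-\operatorname{div}_hu_h).
\end{aligned}
$$
Below, $\phi\in C_c^\infty(U_T)$, and $g_h,\sigma_h$ are as in (10).

**Lemma 6.** *The sequences $\Xi_h$ and $Y_h$ are bounded in $L^r(U_T)$, and $\Xi_h$ is equicontinuous there. For every $b\in\mathcal B$, $\int\phi g_hY_h\to0$.*

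*Proof.* The first line of $\Xi_h$ is a commutator, linear in $v_h$. Its $L^r$ norm is at most $C\|v_h\|_{L^2L^\ell}$, where $1/\ell=1/r-1/s>1/6$. Split $v_h$ into a spatial mollification at a small fixed scale and a remainder, which is uniformly small in $L^2L^\ell$. For the mollified part, use Calderón's estimate [21]:
$$\|\nabla(a\mathcal R_{ik}F-\mathcal R_{ik}(aF))\|_s\lesssim\|\nabla a\|_\infty\|F\|_s.$$
This proves that the commutator is equicontinuous.

The next term of $\Xi_h$ is bounded in $L^2H^1$. The last is the convolution of a locally $L^r$ kernel with a sequence that is bounded in $L^rL^1$ and has fixed compact support. Both terms are therefore bounded and equicontinuous.

The bound on $Y_h$ follows from the boundedness of $\mathcal R_{ik}$, and the contribution of $\mathring X_h$ tends to zero. Put $w_h=\phi\,\mathcal I(b(\rho_h))$. Since $[b(\rho_h)]\to0$ in $L^2(Q)$, Lemma 2(a) gives
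$$\|\phi g_h-w_h\|_{L^2(Q)}+h\|w_h\|_{L^2H^1}\to0.$$
Because $Z_h$ has zero cell means, Poincaré's inequality on each cell gives
$$\Big|\int Z_{h,ik}\,\chi\,\mathcal R_{ik}(\phi g_h)\Big|\lesssim\|\phi g_h-w_h\|_{L^2(Q)}+h\|w_h\|_{L^2H^1}\to0.$$
The last term of $Y_h$ also has zero cell means and is treated in the same way. ∎

By mollification, (10) can be tested with any bounded, compactly supported $W$ such that $\partial_tW\in L^1$ and $\nabla W\in L^3L^s$.

Let $\beta_M(z)=\max(-M,\min(z,M))$. Suppose that $\theta_h$ is locally $W^{1,1}$ in $U_T$ and that $\nabla\theta_h$ is bounded in $L^3L^s$. The choice $W=\phi\beta_M(\theta_h)$ gives, for fixed $b$ and $M$,
$$-\int_{\{|\theta_h|\le M\}}\phi g_h\,\mathcal L_h\theta_h=\int\beta_M(\theta_h)\,(g_h\mathcal L_h\phi+\sigma_h\phi)+o(1).\tag{19}$$
The $o(1)$ is the term $\int j_b\cdot\nabla W$, which tends to zero because $s'<6$. The right side of (19) needs only an $L^1$ bound on the numerical dissipation.

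**Proposition 7.** *The pressures $p_h$ are equi-integrable on compact subsets of $Q$.*

*Proof.* Let $\phi\ge0$. By (18) and Lemma 6, $p_h=F_h-\mathcal L_h\psi_h$ with $F_h$ bounded in $L^r(U_T)$.

First consider the set where $\psi_h$ is large. Integrating $\phi\,\mathcal L_h(\psi_h-\beta_M(\psi_h))$ by parts gives
$$\int_{\{|\psi_h|>M\}}\phi p_h\lesssim\int_{U_T\cap\{|\psi_h|>M\}}|F_h|+|\psi_h|\,(1+|v_h|+|\nabla v_h|).$$
The integrand on the right is bounded in a Lebesgue space with exponent greater than 1. So the left side is at most some $\varepsilon(M)$, independent of $h$, which tends to zero as $M\to\infty$.

For the complementary set, choose a smooth nondecreasing $b_1$ that equals $0$ on $[0,1]$ and $1$ on $[2,\infty)$. Put $b=b_1(\cdot/k)$ with $k\ge1$. Then, uniformly in $k$ and $h$,
$$0\le g_h\le1,\qquad\|g_h\|_{L^1(Q)}+\langle b\rangle\lesssim k^{-\gamma},\qquad\|\sigma_h\|_{L^1(Q)}\lesssim k^{-\gamma/2}.$$
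Use (19) with $\theta_h=\psi_h$, Hölder's inequality and the previous bound. The result is
$$\limsup_{h\to0}\int\phi g_hp_h\le\varepsilon(M)+Ck^{-\gamma/r'}+CMk^{-\gamma/2}.$$
Letting $k\to\infty$ and then $M\to\infty$ shows that the left side tends to zero as $k\to\infty$.

On each time step $p_h$ is constant in time, and the time average of $g_h$ is at least $\frac12\mathbf 1_{\{\rho_h\ge2k\}}$. If $\phi=1$ near a compact set $Q'$, it follows that
$$\lim_{k\to\infty}\limsup_{h\to0}\int_{Q'\cap\{\rho_h\ge2k\}}p_h=0.\qquad∎$$

Let $(\rho_h,\operatorname{div}_hu_h)$ generate a Young measure. A bar denotes integration against it. For example, $\overline{b\operatorname{div}u}$ is the weak limit of $b(\rho_h)\operatorname{div}_hu_h$.

**Proposition 8 (effective viscous flux).** *For every $b\in\mathcal B$,*
$$\overline{p\,b}-\overline p\,\overline b=\nu\big(\overline{b\operatorname{div}u}-\overline b\operatorname{div}u\big)\quad\text{a.e. in }Q.\tag{20}$$

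*Proof.* The product $v_h\cdot\nabla\psi_h$ is bounded in $L^r(U_T)$. By (18) and Proposition 7, $\partial_t\psi_h$ is equi-integrable on compact subsets of $U_T$. By Rellich's theorem, $\psi_h\to\psi$ in $L^1$ on such sets. The limit has $\partial_t\psi$ locally integrable and $\nabla\psi\in L^3L^s$. In particular, $\mathcal L_h(\psi_h-\psi)$ is equi-integrable on $\operatorname{supp}\phi$.

Apply (19) with $\theta_h=\psi_h-\psi$ and a *small* level $M$. The measure of $\operatorname{supp}\phi\cap\{|\theta_h|>M\}$ tends to zero, so
$$\limsup_{h\to0}\Big|\int\phi g_h\,\mathcal L_h(\psi_h-\psi)\Big|\le C_{b,\phi}M.$$
Since $M$ is arbitrary, the limit is zero.

Let $\Xi_h\rightharpoonup\Xi$. By (10), Lemma 6 and the product lemma, $g_hv_h\rightharpoonup\overline bu$ in $L^2L^6$ and $g_h\Xi_h\rightharpoonup\overline b\,\Xi$ in $L^r(U_T)$. Multiply (18) by $\phi g_h$ and pass to the limit. On the left, equi-integrability lets us replace $g_h$ by $b(\rho_h)$. We obtain
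$$\overline{p\,b}-\nu\,\overline{b\operatorname{div}u}=\overline b\,(\Xi-\partial_t\psi-u\cdot\nabla\psi).$$
The case $b=1$ identifies the bracket as $\overline p-\nu\operatorname{div}u$. ∎

## 7. Strong convergence of the density

We follow the oscillation defect method of [13], keeping track of the numerical dissipation.

Extend the densities by their initial values and the velocities by zero for $t<0$. For $b\in\mathcal B$ with $b(0)=0$, the limit of (10) on $(-\infty,T)\times\mathbb R^3$ is
$$\partial_t\overline b+\operatorname{div}(\overline bu)=\overline{(b-\rho b')\operatorname{div}u}-\mathfrak m_b.\tag{21}$$
Here $\mathfrak m_b$ is a measure of mass at most $C\langle b\rangle$. It is nonnegative if $b$ is convex.

**Step 1: oscillations.** Let $T_1$ be smooth and concave, with $T_1(z)=z$ on $[0,1]$ and $T_1=2$ on $[3,\infty)$. Put $T_k=kT_1(\cdot/k)$ and $\varrho_k=\overline{T_k}$. Then $\varrho_k\to\rho$ a.e., and
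$$(p(z)-p(z'))(T_k(z)-T_k(z'))\ge|T_k(z)-T_k(z')|^{\gamma+1}.$$
Integrate this against the Young measure in both $z$ and $z'$. By Jensen's inequality and (20), the finite number $O_k=\int_Q\overline{|T_k-\varrho_k|^{\gamma+1}}$ satisfies
$$O_k\le2\nu\int_Q\overline{(T_k-\varrho_k)\operatorname{div}u}\lesssim O_k^{1/(\gamma+1)}.$$
So $\sup_kO_k<\infty$. By Fatou's lemma,
$$\overline{|\,\cdot-\rho\,|}\in L^{\gamma+1}(Q)\subset L^2(Q).\tag{22}$$

**Step 2: the limit is renormalized.** Let $b\in C^1$, with $b(0)=0$ and $b'=0$ on $[R,\infty)$. Take (21) for $T_k$, mollify it in space and time, and multiply by $b'$ of the mollified function. Remove the time mollification first and then the spatial one. Since $\varrho_k$ is bounded and $u\in L^2H^1$, the commutator tends to zero in $L^1$ by the DiPerna–Lions lemma [22]. Hence
$$\partial_tb(\varrho_k)+\operatorname{div}(b(\varrho_k)u)-(b(\varrho_k)-\varrho_kb'(\varrho_k))\operatorname{div}u$$
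is a measure of mass at most
$$\|b'\|_\infty\Big(C\langle T_k\rangle+\int_{\{\varrho_k\le R\}}\big|\overline{(T_k-\rho T_k')\operatorname{div}u}\big|\Big).$$

We have $\langle T_k\rangle\lesssim k^{1-\gamma}$. If $k\ge2R$ and $\varrho_k\le R$, then
$$|T_k(z)-zT_k'(z)|^2\le T_k(z)^2\mathbf 1_{\{z>k\}}\lesssim k^{1-\gamma}|T_k(z)-\varrho_k|^{\gamma+1}.$$
By Cauchy–Schwarz and Step 1, the mass is $O(k^{(1-\gamma)/2})$. Letting $k\to\infty$ proves (2), with its initial datum.

**Step 3: there are no oscillations.** Choose $\eta_k\in C_c^\infty(0,\infty)$ with $0\le\eta_k\uparrow1$. Define the convex function $L_k\in\mathcal B$ by $L_k(0)=0$ and $L_k''(z)=\eta_k(z)/z$. Then
$$\Theta_k(z):=zL_k'(z)-L_k(z)=\int_0^z\eta_k$$
belongs to $\mathcal B$. It is nondecreasing and 1-Lipschitz, and $\Theta_k(z)\uparrow z$.

Since $p$ and $\Theta_k$ are both nondecreasing, (20) gives $\overline{\Theta_k\operatorname{div}u}\ge\overline{\Theta_k}\operatorname{div}u$. Subtract (2) from (21), both with $b=L_k$, and integrate. For a.e. $t$,
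$$\int_\Omega\overline{L_k(\,\cdot\,|\rho)}(t)=\int_\Omega\big(\overline{L_k}-L_k(\rho)\big)(t)\le\int_Q\big|\Theta_k(\rho)-\overline{\Theta_k}\big|\,|\operatorname{div}u|.$$
The right side tends to zero by (22) and dominated convergence. The left side is nonnegative and nondecreasing in $k$, so it vanishes for every $k$. If $z\ne\rho$, then $L_k(z|\rho)>0$ for large $k$. The Young measure of $\rho_h$ is therefore the Dirac mass at $\rho$, and $\rho_h\to\rho$ in $L^1(Q)$.

**End of the proof of Theorem 1.** Proposition 7 and the $L^\infty L^1$ bound on $p_h$ give $p_h\to p(\rho)$ in $L^1(U_T)$ for every $U\Subset\Omega$. Thus (17) converges to the momentum equation, with its initial datum. The other equations were obtained in Section 5 and Step 2. The energy inequality follows from (5) by weak lower semicontinuity.

Finally, $\sqrt{\rho_h}\,\hat u_h\rightharpoonup\sqrt\rho\,u$ in $L^2(Q)$, and $\rho_h|\hat u_h|^2\to\rho|u|^2$ in distributions by Section 5. So $\sqrt{\rho_h}\,\hat u_h$ converges in measure. Since $m_h$ is bounded in $L^{2\gamma/(\gamma+1)}(Q)$, we conclude that $m_h\to\rho u$ in $L^1(Q)$. ∎
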